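\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{questions}[theorem]{Questions}
\newtheorem{family}[theorem]{Families}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Cas}{\mathcal{C}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
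\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Enveloping skew fields of solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the skew fields of fractions of the enveloping algebras of
finite-dimensional solvable Lie algebras, and of all their prime factors,
over an algebraically closed field of characteristic zero. Besides the center
and the dimension, a complete invariant is a lattice equipped with two nested
subspaces and an alternating form. It is recovered from the skew field by
means of valuations compatible with the commutator. We deduce a criterion for
such a skew field to be a Weyl skew field, and we show that Weyl factors
cancel. Two families are worked out explicitly. The first settles the
classification in dimension three without any hypothesis on valuations.
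\end{abstract}

\maketitle

\section*{Introduction}

Skew fields of fractions of enveloping algebras are basic objects of
noncommutative birational geometry. Let $\Bbbk$ be an algebraically closed
field of characteristic zero. For a finite-dimensional Lie algebra $\fg$ over
$\Bbbk$, put $K(\fg):=\Fract U(\fg)$. Gelfand and Kirillov \cite{GK}
conjectured that $K(\fg)$ is a Weyl skew field whenever $\fg$ is algebraic.
This fails in general \cite{AOV, Pr}, but it holds for solvable algebraic Lie
algebras \cite{BGR, Jo, Mc1}.

A solvable Lie algebra need not be algebraic, and then other skew fields
occur. The two smallest examples have basis $x,y,z$, with $[y,z]=0$ and
\begin{align*}
\fg_\alpha:&\quad [x,y]=y,\quad [x,z]=\alpha z
\qquad(\alpha\in\Bbbk\setminus\QQ),\\
\mathfrak q:&\quad [x,y]=y,\quad [x,z]=y+z.
\end{align*}
Already in \cite{GK} it was noticed that $K(\fg_\alpha)$ is not a Weyl skew
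field. This leads to the following problem.

\begin{question}[Isomorphism Problem]
\label{que0.1}
Let $\fg,\fg'$ be solvable. When is $K(\fg)\cong K(\fg')$? More generally,
when do prime factors of $U(\fg)$ and $U(\fg')$ have isomorphic skew fields of
fractions?
\end{question}

The closest earlier work known to us is that of Alev, Dumas and Lecoutre
\cite{ADL} in dimension three. They show that $K(\fg_\alpha)\cong
K(\fg_\beta)$ when $\alpha$ and $\beta$ lie in one $GL_2(\ZZ)$-orbit. They
obtain the converse, and separate $K(\mathfrak q)$ from the $K(\fg_\alpha)$,
for isomorphisms that are assumed to respect a given valuation. We answer
Question \ref{que0.1} in all dimensions and for arbitrary isomorphisms. Our
starting point is McConnell's description of a localization of each prime
factor.

\begin{definition}
\label{def0.2}
Let $F$ be a field of characteristic zero, $V$ a finite-dimensional $F$-space,
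$\delta$ an alternating form on $V$, and $G$ a finitely generated subgroup of
$V^*$. The algebra $A=A(V,\delta,G)$ is generated by $V$ and the group algebra
$F[G]$, subject to
$$[v,w]=\delta(v,w),\qquad [v,g]=g(v)\,g \qquad (v,w\in V,\ g\in G).$$
Let $V^G$ be the common kernel of the elements of $G$, and let $V^\delta$ be
the radical of $\delta$. We call $A$ a \emph{McConnell algebra} if $V^G\cap
V^\delta=0$. We write $\dim A:=\dim V+\rank G$.
\end{definition}

\begin{theorem}[{\cite{Mc1}; see also \cite[\S\S14.8--14.9]{MR}}]
\label{thm0.3}
Let $\fg$ be solvable, $\fp$ a prime ideal of $U(\fg)$, and $F$ the center of
$\Fract(U(\fg)/\fp)$. The localization of $U(\fg)/\fp$ at its nonzero
$\ad\fg$-eigenvectors is a McConnell algebra over $F$.
\end{theorem}

Isomorphisms between the algebras $A(V,\delta,G)$ themselves were studied in
\cite{Mc2}. Their skew fields have more isomorphisms, since inverting a
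generator of a Weyl algebra changes $G$. The next invariant discards exactly
this freedom.

\begin{definition}
\label{def0.4}
Put $N:=\Hom(G,\ZZ)$, and let $\rho:V\to N_F=\Hom(G,F)$ be evaluation. Set
$$V^\sharp:=\{v\in V\mid \delta(v,V^G)=0\},\qquad
W_0:=\rho(V^\sharp),\qquad W_1:=\rho(V).$$
The restriction of $\delta$ to $V^\sharp$ descends to a form $\delta_0$ on
$W_0$. Let
$$N_0:=\{n\in N\cap W_0\mid \delta_0(n,W_0)=0\}.$$
The \emph{reduced type} of $A$ is the lattice $N/N_0$, together with the
subspaces $W_0/(N_0)_F\subseteq W_1/(N_0)_F$ and the form induced by $\delta_0$
on the first of them. An isomorphism of reduced types is an isomorphism of
lattices that matches the subspaces and the forms.
\end{definition}

\begin{theorem}
\label{thm0.5}
Let $A$ and $A'$ be McConnell algebras over $F$. Then $\Fract A\cong\Fract A'$
as $F$-algebras if and only if $\dim A=\dim A'$ and the reduced types of $A$
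and $A'$ are isomorphic.
\end{theorem}

An isomorphism of skew fields identifies their centers, so Theorems
\ref{thm0.3} and \ref{thm0.5} together answer Question \ref{que0.1}. They also
decide when a Weyl skew field occurs, and they show that Weyl factors cancel
(Corollary \ref{cor4.2}). We make the answer explicit in two cases.

\begin{family}
\begin{enumerate}
\item The Lie algebras with an abelian ideal of codimension one. These include
$\fg_\alpha$ and $\mathfrak q$.
\item The factors of the enveloping algebra of a five-dimensional Lie algebra,
for which $\delta_0$ is a continuous modulus. Here we also determine the
embeddings among the non-Weyl members.
\end{enumerate}
\end{family}

Our use of valuations is in the spirit of the work of Goodearl and Zhang \cite{GZ} on Poisson
fields, which builds on the Poisson valuations of Huang, Tang, Wang and Zhang
\cite{HTWZ}. There one considers valuations on which the bracket has a bounded
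effect, pulls them back along morphisms, and controls the resulting invariants
by the height one primes of a normal model. We use one such valuation on each skew field, with the commutator
in place of the bracket. An isomorphism then yields integer matrices in both
directions, and a controlling theorem shows that they respect $W_1$. To see
that they respect $(W_0,\delta_0)$, and that they are invertible on the reduced
lattices, we use the same valuations to specialize a canonical line in cyclic
homology.

Several other ingredients have precedents. Valuations were used to separate
skew fields in \cite{AD}. Integer matrices in both directions appear in
\cite{Ri, GL}. The logarithm in Lemma \ref{lem2.3} is modeled on \cite{KK}, and
the filtration argument of Proposition \ref{pro3.2} on \cite{Bl}. The
exponential in Definition \ref{def1.2} is an algebraic counterpart of
Elliott's formula for noncommutative tori \cite{El}.

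Section 1 contains a normal form and some linear algebra. Section 2 treats
valuations, and Section 3 treats cyclic homology. Theorem \ref{thm0.5} is
proved in Section 4, and the two families occupy Sections 5 and 6. Section 7
is an appendix on a chain map used in Section 3.

\subsection{Conventions}
Unless stated otherwise, algebras, tensor products and homology are over $F$,
a field of characteristic zero. For an abelian group $H$ we put $H_F:=F\otimes_\ZZ
H$. Throughout, $A=A(V,\delta,G)$ is a McConnell algebra, $D:=\Fract A$, and
$m:=\dim A$. Primes mark the corresponding data for a second algebra $A'$.
Recall that $A$ is a noetherian domain, and that the products of elements of
$G$ with ordered monomials in a basis of $V$ form a basis of $A$. The $s$-th
Weyl algebra is denoted $A_s$.

\section{Some initial results}

The subgroup $N_0$ is a direct summand of $N$. We define
$$G_\red:=\{g\in G\mid N_0(g)=0\},\qquad
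\Cas:=\ker(G_F\to V^*).$$
Thus $N/N_0=\Hom(G_\red,\ZZ)$, and $W_1$ is the annihilator of $\Cas$. We call
$\Cas$ the \emph{Casimir space}. For $\xi=\sum\xi_i\otimes g_i\in\Cas$, the
formal product $\prod g_i^{\xi_i}$ commutes with $A$.

\subsection{A normal form}

\begin{proposition}
\label{pro1.1}
There is a McConnell algebra $A_\red$, determined up to isomorphism by the
reduced type of $A$, such that $D\cong\Fract(A_\red\otimes A_s)$ with
$2s=m-\dim A_\red$. If $G_\red$ is trivial, then $A_\red=F$.
\end{proposition}

\begin{proof}
Let $Z$ be a complement in $V^G$ to the radical of $\delta|_{V^G}$. Then
$V=Z\oplus Z^\perp$, and $A$ is the tensor product of a Weyl algebra with
$A(Z^\perp,\delta,G)$. The second factor has the same $W_0,W_1,\delta_0$. So we
may assume that $V^G$ is isotropic.

Choose $G_0$ with $G=G_\red\oplus G_0$, and let $\overline W_i$ be the set of
elements of $W_i$ that vanish on $G_0$. Then $W_i=\overline W_i\oplus(N_0)_F$.
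Choose $U$ with $\overline W_1=\overline W_0\oplus U$. Since $V^G\cap
V^\delta=0$, the form $\delta$ pairs $V^G$ perfectly with $V/V^\sharp\cong U$.
We identify $V^G$ with $U^*$.

Take a linear section $j:W_1\to V$ of $\rho$. Adding to $j|_{W_0}$ a suitable
map into $U^*$, we arrange that $\delta(jW_0,jU)=0$. Adding to $j|_U$ the map
$r:U\to U^*$ with $\delta(ru,ju')=-\frac12\delta(ju,ju')$, we arrange also that
$\delta(jU,jU)=0$. We obtain an orthogonal decomposition
$$V=\overline W_0\oplus(U\oplus U^*)\oplus(N_0)_F,$$
in which the three forms are $\delta_0$, the hyperbolic form, and zero. Hence
$$A\cong A_\red\otimes A((N_0)_F,0,G_0),\qquad
A_\red:=A(\overline W_0\oplus U\oplus U^*,\delta,G_\red).$$
The algebra $A_\red$ is built from the reduced type and $U$. Repeating the
argument inside $A_\red$ with another complement shows that $U$ does not affect
its isomorphism class. The other factor is a tensor product of algebras with
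generators $x,y^{\pm1}$ and relation $[x,y]=y$. Each of these is a localization
of $A_1$, since $[y^{-1}x,y]=1$.
\end{proof}

\subsection{The period form}

On $\fm:=V\oplus G_F$ define an alternating form $\pi$ by
$$\pi(v,w)=\delta(v,w),\qquad \pi(v,g)=g(v),\qquad \pi(g,h)=0.$$
Fix a basis $(e^a)$ of $\fm$, consisting of a basis of $V$ and a $\ZZ$-basis
$g_1,\dots,g_r$ of $G$. Let $\pi^{ab}:=\pi(e^a,e^b)$, and let $\iota_a$ be the
contractions of $\bigwedge\fm$ with the dual basis. Put
$$\iota:=\tfrac12\sum_{a,b}\pi^{ab}\iota_a\iota_b,\qquad
\vol:=e^1\wedge\dots\wedge e^m.$$

\begin{definition}
\label{def1.2}
The \emph{period form} $\Psi\in\bigwedge G_F$ is the image of
$\exp(\iota)\vol$ under the projection $\bigwedge\fm\to\bigwedge G_F$ that kills
$V$. All its components have degree congruent to $m$ modulo $2$.
\end{definition}

The following lemma says that $\Psi$ is a pure spinor in the sense of
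Chevalley.

\begin{lemma}
\label{lem1.3}
\begin{enumerate}
\item $\Psi\ne0$.
\item For $n\in N_F$ and $\xi\in G_F$, we have $\iota_n\Psi=\xi\wedge\Psi$ if and
only if $n\in W_0$ and $\xi|_{W_0}=\delta_0(n,-)$.
\item $G_\red$ is the smallest direct summand $H$ of $G$ such that
$\Psi\in\bigwedge H_F$. Moreover, $\Cas\subseteq(G_\red)_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The radical of $\pi$ meets $V$ in $V^G\cap V^\delta=0$. So for some
$J\subseteq[1,r]$ the space $V\oplus\bigoplus_{i\in J}Fg_i$ is a complement to
the radical. The coefficient of $\bigwedge_{i\notin J}g_i$ in $\Psi$ is, up to
sign, the Pfaffian of $\pi$ on this space, which is nonzero.

(2) For $e\in\fm$ we have $[\iota,e\wedge]=\iota_{\pi(-,e)}$, and this operator
commutes with $\iota$. Since $e\wedge\vol=0$, it follows that
$$(e\wedge{}+\iota_{\pi(-,e)})\exp(\iota)\vol=0.$$
Take $e=v+\xi$ with $\xi|_V=\delta(v,-)$. Then $\pi(-,e)$ vanishes on $V$ and
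equals $-\rho(v)$ on $G_F$. Projecting gives $\xi\wedge\Psi=\iota_{\rho(v)}\Psi$.

Now $\delta(v,-)$ lies in the span of $G$ exactly when $v\in V^\sharp$. So the
pairs $(\rho(v),\xi)$ just obtained satisfy the stated condition. Conversely,
let $(n,\xi)$ satisfy it, and write $n=\rho(v)$ with $v\in V^\sharp$. The
functional $\xi|_V-\delta(v,-)$ vanishes on $V^\sharp$, so it equals
$\delta(v_0,-)$ for some $v_0\in V^G$. Replacing $v$ by $v+v_0$ shows that
$(n,\xi)$ is one of our pairs. These pairs form a space of dimension $r$.

On the other hand, $(\xi\wedge{}-\iota_n)^2=-\xi(n)$. By (1), the pairs with
$\iota_n\Psi=\xi\wedge\Psi$ form an isotropic subspace of $N_F\oplus G_F$, which
has dimension at most $r$. The assertion follows.

(3) By (2), $N_0=\{n\in N\mid\iota_n\Psi=0\}$, which gives the first statement.
The second holds because $N_0\subseteq W_1$.
\end{proof}

A homomorphism $G\to G'$ induces a map $\bigwedge G_F\to\bigwedge G'_F$, which
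we denote by the same letter.

\begin{lemma}
\label{lem1.4}
Let $\theta:G\to G'$ and $\theta':G'\to G$ be homomorphisms such that
$\theta(\Psi)=c\Psi'$ and $\theta'(\Psi')=c^{-1}\Psi$ for some $c\in F^\times$.
Then $\theta$ restricts to an isomorphism $G_\red\to G'_\red$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem1.3}(3), the saturation of $\theta(G_\red)$ contains
$G'_\red$, and symmetrically for $\theta'$. So the two ranks agree, and
$\theta,\theta'$ restrict to injections between $G_\red$ and $G'_\red$.

The endomorphism $\tau:=\theta'\theta$ of $G_\red$ fixes $\Psi$. Its eigenvalues
are algebraic integers. Write $(G_\red)_\QQ=X\oplus Y$ with $X$ and $Y$ stable
under $\tau$, where the eigenvalues on $X$ are units and those on $Y$ are not.
If $b>0$, each eigenvalue of $\tau$ on $\bigwedge^aX\otimes\bigwedge^bY$ is a
product of algebraic integers, one of which is not a unit. So it differs from
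$1$. Hence $\Psi\in\bigwedge(F\otimes_\QQ X)$, and $Y=0$ by Lemma
\ref{lem1.3}(3). Thus $\det\tau=\pm1$, and both restrictions are bijective.
\end{proof}

\section{Valuations and the Casimir space}

The next definition is the analog for commutators of \cite[Definition
3.1]{GZ}.

\begin{definition}
Let $B$ be a skew field over $F$ and $w\in\ZZ$. A \emph{$w$-valuation} on $B$ is
a valuation $\nu:B\to\ZZ\cup\{\infty\}$, trivial on $F^\times$, such that
$$\nu([a,b])\ge\nu(a)+\nu(b)-w\qquad\forall\;a,b\in B.$$
\end{definition}

We only need $w=-1$. In that case $\gr_\nu B$ is commutative. Let $\sigma(a)$
denote the leading term of $a\in B^\times$. Then $\gr_\nu B$ is a Poisson
algebra, in which $\{\sigma(a),\sigma(b)\}$ is the class of $[a,b]$ in the
component of value $\nu(a)+\nu(b)+1$.

We construct a $(-1)$-valuation on $D$. Let $V_0$ be a maximal isotropic
subspace of $V^G$, and let $V_1$ be a complement of $V_0$ in $V$. Filter $A$ by
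giving $G$ and $V_0$ degree $0$, and $V_1$ degree $1$. The associated graded
algebra is
$$P:=F[G]\otimes S(V).$$
Its bracket is given by $\{v,g\}=g(v)g$, $\{g,h\}=0$ and
$\{v,w\}=\bar\delta(v,w)$. Here $\bar\delta$ is zero on $V_1\times V_1$ and
agrees with $\delta$ on $V_0\times V$.

Since $P$ is a domain, $-\deg$ extends to a valuation $\nu$ on $D$. The Leibniz
rule and the identity $[a^{-1},b]=-a^{-1}[a,b]a^{-1}$ show that $\nu$ is a
$(-1)$-valuation. We call it the \emph{standard valuation}. The algebra
$\gr_\nu D$ is the localization of $P$ at its nonzero homogeneous elements. We
regard it as a subalgebra of the Poisson field $E:=\Fract P$.

\begin{lemma}
\label{lem2.2}
\begin{enumerate}
\item $P$ has no proper nonzero Poisson ideals.
\item The center of $D$ is $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v\in V^G\cap V^{\bar\delta}$. Then $\delta(v,V_0)=0$, so $v\in V_0$ by
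maximality. Thus $\delta(v,-)=\bar\delta(v,-)=0$, and $v=0$. Consequently, $G$
and the functionals $\bar\delta(v,-)$ span $V^*$.

Let $I$ be a nonzero Poisson ideal. The commuting operators $\{v,-\}$ are
locally finite, and their joint generalized eigenspaces are the spaces
$gS(V)$. So $I$ is $G$-graded, and $I\cap S(V)\ne0$. This intersection is stable
under all $\{v,-\}$ and $g^{-1}\{g,-\}$, hence under all partial derivatives.
Therefore $1\in I$.

(2) Let $z\in E^\times$ be Poisson central. Applying (1) to $\{a\in P\mid za\in
P\}$ and then to $zP$, we see that $z$ is a unit of $P$. So $z=cg$ with $c\in
F^\times$ and $g\in G$, and centrality forces $g=1$. Hence every nonzero central
element of $D$ has value $0$ and leading term in $F$. Subtracting that leading
term leaves a central element of positive value, which must be zero.
\end{proof}

\begin{lemma}
\label{lem2.3}
Let $\widehat D$ be the completion of $D$ at $\nu$. For $a\in D^\times$, put
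$T_a(b):=aba^{-1}-b$. Then $\ell_a:=\log(1+T_a)$ converges to a derivation of
$\widehat D$. For $b\in D^\times$ we have $\nu(\ell_a(b))\ge\nu(b)+1$, and the
class of $\ell_a(b)$ in the component of value $\nu(b)+1$ is
$\{\sigma(a),\sigma(b)\}/\sigma(a)$.
\end{lemma}

\begin{proof}
Since $T_a(b)=[a,b]a^{-1}$, the operator $T_a$ raises values by at least $1$. So
the series converges, and $\ell_a-T_a$ raises values by at least $2$. In
characteristic zero, the logarithm of a pro-unipotent automorphism is a
derivation.
\end{proof}

Since $P$ is factorial, $E^\times/F^\times$ is the direct sum of $G$ and a free
abelian group on the primes of $P$. In particular,
$\Cas\subseteq G_F\subseteq(E^\times/F^\times)_F$. The following result plays the
role of \cite[Theorem 3.8]{GZ}.

\begin{theorem}[Controlling theorem]
\label{thm2.4}
Let $a_i\in D^\times$ and $\xi_i\in F$, and suppose that $\sum_i\xi_i\ell_{a_i}$
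vanishes on $D$. Then $\sum_i\xi_i\otimes\sigma(a_i)\in\Cas$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem2.3},
\begin{equation}
\label{E2.4.1}\tag{E2.4.1}
\sum_i\xi_i\,\frac{\{\sigma(a_i),b\}}{\sigma(a_i)}=0\qquad\forall\;b\in P.
\end{equation}
Let $p$ be a prime element of $P$, with valuation $\nu_p$. By Lemma
\ref{lem2.2}(1), there is some $b\in P$ with $\{p,b\}\notin pP$. Modulo the local
ring $P_{(p)}$, the left side of \eqref{E2.4.1} equals
$$\Bigl(\sum_i\xi_i\nu_p(\sigma(a_i))\Bigr)\frac{\{p,b\}}{p}.$$
So the scalar in parentheses is zero for every $p$. This means that
$\sum_i\xi_i\otimes\sigma(a_i)$ lies in $G_F$. Taking $b\in V$ in
\eqref{E2.4.1} shows that it lies in $\Cas$.
\end{proof}

\begin{corollary}
\label{cor2.5}
Let $\phi:D\to D'$ be an $F$-algebra isomorphism. If
$\sum_i\xi_i\otimes g_i\in\Cas$, then
$\sum_i\xi_i\otimes\sigma'(\phi(g_i))\in\Cas'$.
\end{corollary}

\begin{proof}
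In $A$ we have $gvg^{-1}=v-g(v)$. So $\ell_{\phi(g)}$ kills $\phi(G)$ and sends
$\phi(v)$ to $-g(v)$. The derivation $\sum_i\xi_i\ell_{\phi(g_i)}$ therefore
kills $\phi(A)$, and hence all of $D'$. Apply Theorem \ref{thm2.4} to $D'$.
\end{proof}

To return from $E^\times$ to $G$, we use one more valuation. We view
$\bigwedge G_F$ as a space of differential forms, with $g$ corresponding to
$\dlog g$.

\begin{lemma}
\label{lem2.6}
There are a homomorphism $\lambda:E^\times/F^\times\to G$, equal to the identity
on $G$, and a linear map $H^*_{\mathrm{dR}}(E/F)\to\bigwedge G_F$ such that
$$[\dlog a_1\wedge\dots\wedge\dlog a_k]\longmapsto
\lambda(a_1)\wedge\dots\wedge\lambda(a_k)\qquad(k\ge0,\ a_i\in E^\times).$$
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_m$ consist of a basis of $G$ and a basis of $V$. Embed $E$ in
$F((z_1))\cdots((z_m))$. Write a differential form as $\sum_Jf_J\dlog z_J$, and
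replace each $f_J$ by its constant term. This operation kills formally exact
forms.

Each $a\in E^\times$ factors as $cz^{n(a)}\prod_j(1+z_j\varepsilon_j)$, where
$c\in F^\times$, $n(a)\in\ZZ^m$ and
$\varepsilon_j\in F((z_1))\cdots((z_{j-1}))[[z_j]]$. The map $n$ is a
homomorphism. The last factors have logarithms, so
$\dlog a-\sum_jn(a)_j\dlog z_j$ is formally exact. Hence the constant term of
$\bigwedge_i\dlog a_i$ is $\bigwedge_in(a_i)$. Now project $\ZZ^m$ onto $G$.
\end{proof}

\section{A canonical line in cyclic homology}

We use the following facts from \cite[\S\S2.1, 3.4]{Lo}. The cyclic homology of
an algebra $R$ is computed both by the normalized mixed complex $(C(R),b,B)$
and by Connes' complex $C^\lambda(R)$. There is a natural map $I:HH_n(R)\to
HC_n(R)$. If $R$ is a localization of a smooth commutative algebra of dimension
at most $m$, the Hochschild--Kostant--Rosenberg map
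$$a_0\otimes\dots\otimes a_n\longmapsto\tfrac1{n!}\,a_0\,da_1\wedge\dots\wedge da_n$$
induces an isomorphism on Hochschild homology and a natural isomorphism
\begin{equation}
\label{E3.0.1}\tag{E3.0.1}
HC_n(R)\cong\bigoplus_{j\ge0}H^{n-2j}_{\mathrm{dR}}(R)\qquad(n\ge m).
\end{equation}
In particular, if $H$ is a free abelian group of rank at most $m$, each
$\eta\in\bigwedge H_F$ of the same parity as $m$ defines a class
$[\eta]\in HC_m(F[H])$.

\begin{lemma}
\label{lem3.1}
$HH_n(D)=0$ for $n>m$, and $\dim HH_m(D)=1$.
\end{lemma}

\begin{proof}
Let $S$ be the commutative algebra $F[G]\otimes S(V)$. The assignments
$$v\mapsto v\otimes1-1\otimes v,\qquad g\mapsto g\otimes g^{-1}$$
define a homomorphism $\kappa:S\to A^e=A\otimes A^{\mathrm{op}}$. The map
$A\otimes S\to A^e$, $a\otimes s\mapsto(a\otimes1)\kappa(s)$, is bijective, as one
sees by filtering by degree in $V$. So $A^e$ is free over $S$, and
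$A^e\otimes_SF\cong A$, where $v$ acts on $F$ as $0$ and $g$ acts as $1$.

Since $D$ is an Ore localization of $A$, we obtain
$$HH_n(D)\cong\Tor^{A^e}_n(D,A)\cong\Tor^S_n(D,F).$$
The last group is computed by the Koszul complex of $m$ commuting operators on
$D$. It vanishes for $n>m$. For $n=m$ it is the centralizer of $V$ and $G$ in
$D$, which is $F$ by Lemma \ref{lem2.2}(2).
\end{proof}

The standard valuation allows us to specialize cyclic homology classes.

\begin{proposition}
\label{pro3.2}
There is a linear map $\res:HC_m(D)\to\bigwedge G_F$ with the following
property. Let $H$ be a free abelian group of rank at most $m$, let
$f:F[H]\to D$ be an algebra homomorphism, and put
$\theta_f:=\lambda\sigma f:H\to G$. Then $\res(f_*[\eta])=\theta_f(\eta)$ for all
$\eta\in\bigwedge H_F$ of the same parity as $m$.
\end{proposition}

\begin{proof}
Let $\mathcal F^i\subseteq C^\lambda(D)$ be the subcomplex spanned by the tensors
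$a_0\otimes\dots\otimes a_n$ with $\sum_j\nu(a_j)\ge i$. The filtration on each
finite-dimensional subspace of $D$ splits, so $\gr$ commutes with tensor powers
of $D$. It also commutes with coinvariants of finite groups, because $F$ has
characteristic zero. Hence $\mathcal F^i/\mathcal F^{i+1}$ is the component of
weight $i$ in $C^\lambda(\gr_\nu D)$.

Contraction with the Euler vector field shows that the de Rham cohomology of
$\gr_\nu D$ vanishes in nonzero weights. By \eqref{E3.0.1},
$$H_n(\mathcal F^i/\mathcal F^{i+1})=0\qquad(i\ne0,\ n\ge m).$$
By induction and passage to the direct limit, $H_n(C^\lambda(D)/\mathcal F^0)=0$
for $n\ge m$. Thus $H_m(\mathcal F^0)\to HC_m(D)$ is bijective. We define $\res$
to be the composite
$$HC_m(D)\cong H_m(\mathcal F^0)\to HC_m(\gr_\nu D)\to
H^*_{\mathrm{dR}}(E/F)\to\textstyle\bigwedge G_F,$$
where the last map comes from Lemma \ref{lem2.6}.

The class $[\eta]$ has degree zero in the $H$-grading. So it is represented by a
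combination of tensors $h_0\otimes\dots\otimes h_n$ with $h_j\in H$ and
$h_0\cdots h_n=1$. The map $f$ sends these tensors into $\mathcal F^0$. Their
images in $\mathcal F^0/\mathcal F^1$ are obtained by applying the algebra
homomorphism $F[H]\to\gr_\nu D$, $h\mapsto\sigma(f(h))$. The assertion now follows
from the naturality of \eqref{E3.0.1} and Lemma \ref{lem2.6}.
\end{proof}

\begin{theorem}
\label{thm3.3}
The image of $[\Psi]$ in $HC_m(D)$ is nonzero, and it spans $I(HH_m(D))$.
\end{theorem}

\begin{proof}
Let $\Omega^\bullet$ be the de Rham complex of $S=F[G]\otimes S(V)$. We identify
$\fm$ with the span of the forms $dv$ and $\dlog g$, so that
$\Omega^\bullet=S\otimes\bigwedge\fm$. Extend $\iota$ to be $S$-linear, and put
$b_\pi:=d\iota-\iota d$. Proposition \ref{pro7.1} gives a quasi-isomorphism of
mixed complexes
$$(C(A),b,B)\longrightarrow(\Omega^\bullet,b_\pi,d),$$
whose restriction to $C(F[G])$ is the Hochschild--Kostant--Rosenberg map.

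Since $\Omega^n=0$ for $n>m$, the group $HC_m(A)$ is the homology of
$(\Omega^\bullet,d+b_\pi)$ in the parity of $m$. By \eqref{E7.0.1} the operator
$b_\pi$ commutes with $\iota$, so
$$\exp(\iota)(d+b_\pi)=d\exp(\iota).$$
Thus $\exp(\iota)$ identifies $HC_m(A)$ with the de Rham cohomology of $S$ in that
parity.

The form $\vol$ is a $b_\pi$-cycle by \eqref{E7.0.1}, so it defines a class in
$HH_m(A)$. Its image under $I$ corresponds to $\exp(\iota)\vol$. This form is
cohomologous to $\Psi$, because all terms containing some $dv$ are exact. On the
other hand, $\iota$ kills $\bigwedge G_F$, so the image of $[\Psi]$ in $HC_m(A)$
also corresponds to $\Psi$. The two classes are therefore equal.

It follows that the image of $[\Psi]$ in $HC_m(D)$ lies in $I(HH_m(D))$. By
Proposition \ref{pro3.2}, $\res$ sends it to $\Psi$, which is nonzero. Lemma
\ref{lem3.1} completes the proof.
\end{proof}

\begin{corollary}
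\label{cor3.4}
Suppose that $\dim A=\dim A'$, and let $\phi:D\to D'$ be an $F$-algebra
homomorphism. Put $\theta_\phi:=\lambda'\sigma'\phi|_G:G\to G'$. There is a unique
$c_\phi\in F$ such that $\phi_*[\Psi]=c_\phi[\Psi']$ in $HC_m(D')$, and
$\theta_\phi(\Psi)=c_\phi\Psi'$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{thm3.3} and the naturality of $I$.
For the second, apply the map $\res$ of $D'$.
\end{proof}

\section{The isomorphism problem}

The following statement contains Theorem \ref{thm0.5}.

\begin{theorem}[Isomorphism Problem]
\label{thm4.1}
For McConnell algebras $A$ and $A'$ over $F$, the following are equivalent.
\begin{enumerate}
\item $\Fract A\cong\Fract A'$ as $F$-algebras.
\item $\dim A=\dim A'$, and the reduced types are isomorphic.
\item $\dim A=\dim A'$, and $A_\red\cong A'_\red$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$: Let $\phi:D\to D'$ be an isomorphism. By Lemma \ref{lem3.1},
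$\dim A=\dim A'$. Put $\theta:=\theta_\phi$ and $\theta':=\theta_{\phi^{-1}}$. The
scalars $c_\phi$ and $c_{\phi^{-1}}$ of Corollary \ref{cor3.4} are mutually
inverse, because $\phi_*$ and $(\phi^{-1})_*$ are. By Lemma \ref{lem1.4}, $\theta$
restricts to an isomorphism $G_\red\to G'_\red$ taking $\Psi$ to a nonzero
multiple of $\Psi'$. The same holds for $\theta'$ in the other direction.

Applying $\lambda'$ to Corollary \ref{cor2.5} gives $\theta(\Cas)\subseteq\Cas'$.
Likewise $\theta'(\Cas')\subseteq\Cas$. These spaces lie in $(G_\red)_F$ and
$(G'_\red)_F$, where $\theta$ and $\theta'$ are injective. Hence
$\theta(\Cas)=\Cas'$.

It remains to read off the reduced type. The space $W_1/(N_0)_F$ is the
annihilator of $\Cas$ in $\Hom(G_\red,F)$. By Lemma \ref{lem1.3}(2), the space
$W_0/(N_0)_F$ consists of those $n\in\Hom(G_\red,F)$ for which
$\iota_n\Psi=\xi\wedge\Psi$ for some $\xi\in(G_\red)_F$, and then
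$\delta_0(n,n')=\xi(n')$. So the transpose of $\theta|_{G_\red}$ is an isomorphism
of reduced types.

$(2)\Rightarrow(3)\Rightarrow(1)$: These follow from Proposition \ref{pro1.1}. For
the second implication, note that $\dim A_\red=\dim A'_\red$ by Lemma
\ref{lem3.1}.
\end{proof}

\begin{corollary}
\label{cor4.2}
Let $\fg,\fg'$ be solvable Lie algebras over $\Bbbk$. Let $R,R'$ be prime factors
of their enveloping algebras, and let $A,A'$ be the McConnell algebras over
$F,F'$ given by Theorem \ref{thm0.3}.
\begin{enumerate}
\item $\Fract R\cong\Fract R'$ as $\Bbbk$-algebras if and only if
$\dim A=\dim A'$ and the reduced types are isomorphic after identifying $F$ with
$F'$ by some $\Bbbk$-isomorphism.
\item $\Fract R$ is a Weyl skew field over its center if and only if $W_0=N_F$
and $\delta_0=0$.
\item If $\Fract(R\otimes_\Bbbk A_s(\Bbbk))\cong\Fract(R'\otimes_\Bbbk A_s(\Bbbk))$
for some $s$, then $\Fract R\cong\Fract R'$.
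\end{enumerate}
\end{corollary}

\begin{proof}
(1) An isomorphism restricts to the centers. Transport $A$ along this
restriction and apply Theorem \ref{thm4.1}.

(2) Weyl algebras are the McConnell algebras with $G$ trivial. By Theorem
\ref{thm4.1} and Proposition \ref{pro1.1}, $\Fract R$ is a Weyl skew field
exactly when $N_0=N$. This is the stated condition.

(3) Tensoring with $A_s$ preserves the center and the reduced type, and it adds
$2s$ to the dimension.
\end{proof}

When the Casimir space is large enough, the standard valuation itself is
canonical. The next result applies to each $K(\fg_\alpha)$.

\begin{proposition}[Automorphism Problem]
\label{pro4.3}
Suppose that $V^G=0$, and that $\Cas\not\subseteq H_F$ for every proper direct
summand $H$ of $G$. Then every $F$-automorphism $\phi$ of $D$ preserves $\nu$, and
it acts on $\gr_\nu D$ by
$$g\mapsto c_g\theta(g),\qquad v\mapsto v',$$
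where $c_g\in F^\times$, $\theta\in GL(G)$, and $v'\in V$ is determined by
$\theta(g)(v')=g(v)$ for all $g\in G$.
\end{proposition}

\begin{proof}
Let $p$ be a prime of $P$. By Corollary \ref{cor2.5}, the homomorphism
$g\mapsto\nu_p(\sigma\phi(g))$ kills $\Cas$, so it is zero. Thus
$\sigma\phi(g)=c_g\theta(g)$ with $\theta=\theta_\phi$. Since $G_\red=G$, the proof
of Theorem \ref{thm4.1} shows that $\theta\in GL(G)$ and $\theta(\Cas)=\Cas$. So
$v\mapsto v'$ is a well-defined automorphism of $V$.

Let $v\ne0$. The relations $[\phi(v),\phi(g)]=g(v)\phi(g)$ force
$\nu(\phi(v))\le-1$. If the inequality were strict, $\sigma\phi(v)$ would Poisson
commute with $G$. But $G$ spans $V^*$, so the Poisson centralizer of $G$ in $E$ is
$\Fract F[G]$, which has degree zero. Hence $\nu(\phi(v))=-1$. Now
$\sigma\phi(v)-v'$ is homogeneous of degree one and Poisson commutes with $G$, so
it is zero. The leading terms of the $\phi(g)$ and $\phi(v)$ thus define a graded
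automorphism of $P$. Using the monomial basis of $A$, we conclude that
$\nu\phi=\nu$.
\end{proof}

\section{Family (1): an abelian ideal of codimension one}

Let $\fg=\Bbbk x\ltimes\fa$, where $\fa$ is abelian of dimension $n$ and
$M:=\ad x|_\fa$ is nonzero. Let $\Lambda\subseteq\Bbbk$ be the additive group
generated by the eigenvalues of $M$, and let $r$ be its rank. Put
$\varepsilon:=0$ if $M$ is semisimple, and $\varepsilon:=1$ otherwise.

\begin{proposition}[Isomorphism Problem]
\label{pro5.1}
\begin{enumerate}
\item $K(\fg)$ is a Weyl skew field if and only if $r+\varepsilon=1$.
\item Suppose that $r+\varepsilon\ge2$, and let $\fg'$ be another member of the
family. Then $K(\fg)\cong K(\fg')$ if and only if $n=n'$,
$\varepsilon=\varepsilon'$, and $\Lambda'=c\Lambda$ for some $c\in\Bbbk^\times$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M=M_s+M_n$ be the Jordan decomposition, extended to derivations of
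$\Fract S(\fa)$. Choose a Jordan basis of $\fa$. If $\varepsilon=0$, call its
elements $b_j$. If $\varepsilon=1$, choose basis elements $y,z$ with $M_nz=y$ and
$M_ny=0$. Put $u:=z/y$, so that $M_su=0$ and $M_nu=1$. Let the $b_j$ be the
elements $\sum_i(-u)^iM_n^i(a)/i!$, for the basis elements $a\ne z$. They are
killed by $M_n$, and together with $u$ they generate $\Fract S(\fa)$.

In both cases the $b_j$ are algebraically independent eigenvectors of $\ad x$,
and their eigenvalues generate $\Lambda$. So the group of Laurent monomials in the
$b_j$ maps onto $\Lambda$. Its kernel generates a purely transcendental field $F$
of transcendence degree $n-r-\varepsilon$. Let $G\cong\Lambda$ be a complement to
the kernel. Then $K(\fg)=\Fract A(V,\delta,G)$ over $F$, where
\begin{itemize}
\item $V=Fx$ if $\varepsilon=0$;
\item $V=Fx\oplus Fu$ and $\delta(x,u)=1$ if $\varepsilon=1$.
\end{itemize}
We have $\dim A=r+1+\varepsilon$ and $\delta_0=0$. The space $W_1$ is spanned by
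the inclusion $\Lambda\to F$. Moreover, $W_0=W_1$ if $\varepsilon=0$, and $W_0=0$
if $\varepsilon=1$. Part (1) now follows from Corollary \ref{cor4.2}(2).

If $r+\varepsilon\ge2$, then $N_0=0$. So the center, the dimension and the reduced
type determine $n$, $r$, $\varepsilon$ and the homothety class of $\Lambda$, and
conversely. Apply Corollary \ref{cor4.2}(1), noting that a scalar of $F$ that
carries $\Lambda$ to $\Lambda'$ lies in $\Bbbk$.
\end{proof}

\begin{corollary}
Let $\alpha,\beta\in\Bbbk\setminus\QQ$. Then $K(\fg_\alpha)\cong K(\fg_\beta)$ if
and only if
$$\beta=\frac{a\alpha+b}{c\alpha+d}\qquad\text{for some }
\begin{pmatrix}a&b\\c&d\end{pmatrix}\in GL_2(\ZZ).$$
No $K(\fg_\alpha)$ is isomorphic to $K(\mathfrak q)$.
\end{corollary}

\begin{proof}
For $\fg_\alpha$ we have $\Lambda=\ZZ+\ZZ\alpha$ and $\varepsilon=0$. For
$\mathfrak q$ we have $\Lambda=\ZZ$ and $\varepsilon=1$.
\end{proof}

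\section{Family (2): a continuous modulus}

Let $\mathfrak h$ have basis $x_1,x_2,y_1,y_2,z$, with nonzero brackets
$$[x_1,y_1]=y_1,\qquad[x_2,y_2]=y_2,\qquad[x_1,x_2]=z.$$
For $c\in\Bbbk$, put $L_c:=\Fract\bigl(U(\mathfrak h)/(z-c)\bigr)$. All weights in
this example are integers, so the previous section offers nothing to distinguish
the $L_c$.

\begin{proposition}
\label{pro6.1}
\begin{enumerate}
\item {\rm(Isomorphism Problem)} $L_c\cong L_{c'}$ if and only if $c'=\pm c$.
Moreover, $L_c$ is a Weyl skew field if and only if $c=0$.
\item {\rm(Embedding Problem)} Let $c'\ne0$. Then $L_c$ embeds in $L_{c'}$ as a
$\Bbbk$-algebra if and only if $c'\in\ZZ c$.
\item $K(\mathfrak h)$ is not a Weyl skew field.
\end{enumerate}
\end{proposition}

\begin{proof}
Inverting $y_1$ and $y_2$ gives the McConnell algebra with
$V=\Bbbk x_1\oplus\Bbbk x_2$, $\delta(x_1,x_2)=c$ and $G=\langle y_1,y_2\rangle$.
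Here $W_0=W_1=N_\Bbbk$ and $\delta_0=\delta$. So (1) follows from Theorem
\ref{thm4.1} and Corollary \ref{cor4.2}(2). The same description over $F=\Bbbk(z)$
gives (3).

(2) By Lemma \ref{lem1.3}(2), $\Psi$ is a nonzero multiple of
$1+c\,y_1\wedge y_2$. If $\phi$ is an embedding, Corollary \ref{cor3.4} gives
$c'=c\det\theta_\phi$. Conversely, suppose that $c'=kc$ with $k\in\ZZ$. The
elements $x_1/k$, $x_2$, $y_1^k$, $y_2$ of $L_{c'}$ satisfy the defining relations
of the McConnell algebra for $c$. The resulting homomorphism carries the monomial
basis to linearly independent elements, so it extends to $L_c$.
\end{proof}

We close with some questions that our method leaves open.

\begin{questions}
\begin{enumerate}
\item For which McConnell algebras $A$ is every endomorphism of $\Fract A$ an
automorphism?
\item In Proposition \ref{pro4.3}, which automorphisms act trivially on
$\gr_\nu D$?
\item Does Theorem \ref{thm4.1} extend to the algebras in which $F[G]$ is replaced
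by a quantum torus?
\end{enumerate}
\end{questions}

\section{Appendix: A small mixed complex}

Models of the following kind are due to Brylinski \cite{Br} and Kassel \cite{Ka}.
The simplex integral below is the one used for Weyl algebras in \cite{FFS, GLX}.
We include a proof because here $\pi$ may be degenerate and some generators are
inverted.

Keep the notation of the proof of Theorem \ref{thm3.3}. Let $\partial_a$ be the
commuting derivations of $S$ defined by $df=\sum_a(\partial_af)e^a$. They act on
$\Omega^\bullet=S\otimes\bigwedge\fm$ through the first factor. Cartan's formula
gives
\begin{equation}
\label{E7.0.1}\tag{E7.0.1}
b_\pi=-\sum_{a,b}\pi^{ab}\iota_a\partial_b.
\end{equation}
On $S^{\otimes(n+1)}$, let $\partial_a^{(i)}$ act in position $i\in[0,n]$, and put
$$\pi_{ij}:=\sum_{a,b}\pi^{ab}\partial_a^{(i)}\partial_b^{(j)},\qquad
d_i:=\sum_ae^a\partial_a^{(i)}.$$
The $\pi_{ij}$ commute with each other, and $\pi_{ji}=-\pi_{ij}$. They lower the
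total degree in $V$, so their exponentials are defined.

The Moyal product $f*h:=\mult\exp(\frac12\pi_{01})(f\otimes h)$ is associative, and
it satisfies the relations of Definition \ref{def0.2}. Comparing bases, we may
identify $A$ with $(S,*)$.

\begin{proposition}
\label{pro7.1}
Let $\Delta_n$ be the simplex $0=t_0\le t_1\le\dots\le t_n\le1$, and put
$$\mathcal E:=\exp\Bigl(\sum_{i<j}(\tfrac12-t_j+t_i)\pi_{ij}\Bigr),\qquad
\chi_n:=\int_{\Delta_n}\mult\circ(d_1\wedge\dots\wedge d_n)\circ\mathcal E\;dt.$$
Then $\chi:(C(A),b,B)\to(\Omega^\bullet,b_\pi,d)$ is a quasi-isomorphism of mixed
complexes. On $C(F[G])$ it is the Hochschild--Kostant--Rosenberg map.
\end{proposition}

\begin{proof}
On each tensor the integrand is a polynomial in $t$, so the integral makes sense
over $F$. It vanishes on tensors with an entry $1$ in a position $i\ge1$. Thus
$\chi$ is defined on the normalized complex.

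We have $\partial\mathcal E/\partial t_k=\sum_j\pi_{kj}\mathcal E$. Together with
\eqref{E7.0.1}, this gives
$$b_\pi\chi_n=\sum_{k=1}^n(-1)^k\int_{\Delta_n}\frac{\partial}{\partial t_k}
\Bigl(\mult\circ(d_1\wedge\dots\widehat{d_k}\dots\wedge d_n)\circ\mathcal E\Bigr)dt.$$
Integrate the $k$-th term over $t_k\in[t_{k-1},t_{k+1}]$, where $t_{n+1}:=1$. We
collect the boundary terms face by face.
\begin{itemize}
\item On the face $t_1=0$, the factor $\exp(\frac12\pi_{01})$ produces $a_0*a_1$.
The sign is $+1$.
\item On the face $t_k=t_{k+1}$ with $1\le k<n$, there are two terms, both with
sign $(-1)^k$. They combine to $d_k+d_{k+1}$, which is the differential applied to
$a_k*a_{k+1}$.
\item On the face $t_n=1$ we have $(\frac12-1+t_i)\pi_{in}=(\frac12-t_i)\pi_{ni}$.
This produces $a_n*a_0$ in position $0$, with sign $(-1)^n$.
\end{itemize}
Therefore $b_\pi\chi_n=\chi_{n-1}b$.

Next, $\mathcal E$ depends only on the relative positions of the points $t_i$ on
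the circle $\mathbb R/\ZZ$, because $(\frac12-s)\pi_{ij}=(\frac12-(1-s))\pi_{ji}$.
Recall that
$$B(a_0\otimes\dots\otimes a_n)=\sum_{k=0}^n(-1)^{nk}\,
1\otimes a_k\otimes\dots\otimes a_n\otimes a_0\otimes\dots\otimes a_{k-1}.$$
In $\chi_{n+1}B$, the sign $(-1)^{nk}$ restores the order
$d_0\wedge\dots\wedge d_n$. The $n+1$ domains of integration together form the set
of all configurations on the circle with the given cyclic order. Integrating out
the rotation, we get
$$\chi_{n+1}B=\int_{\Delta_n}\mult\circ(d_0\wedge\dots\wedge d_n)\circ\mathcal E\;dt
=d\chi_n.$$

Finally, filter both complexes by total degree in $V$, with $dv$ in degree one.
These filtrations are exhaustive and bounded below. Since $\Delta_n$ has volume
$1/n!$, the associated graded map is the Hochschild--Kostant--Rosenberg
quasi-isomorphism $(C(S),b)\to(\Omega^\bullet,0)$. So $\chi$ is a
quasi-isomorphism. The last statement holds because the $\pi_{ij}$ vanish on
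tensors from $F[G]$.
\end{proof}

\begin{thebibliography}{HTWZ}

\bibitem[AD]{AD}
J. Alev and F. Dumas, \emph{Sur le corps des fractions de certaines alg\`ebres
quantiques}, J. Algebra \textbf{170} (1994), 229--265.

\bibitem[ADL]{ADL}
J. Alev, F. Dumas and C. Lecoutre, \emph{Rational equivalence for enveloping
algebras of three-dimensional Lie algebras}, arXiv:2211.05706.

\bibitem[AOV]{AOV}
J. Alev, A. Ooms and M. Van den Bergh, \emph{A class of counterexamples to the
Gel'fand--Kirillov conjecture}, Trans. Amer. Math. Soc. \textbf{348} (1996),
1709--1716.

\bibitem[Bl]{Bl}
J. Block, \emph{Cyclic homology of filtered algebras}, $K$-Theory \textbf{1}
(1987), 515--518.

\bibitem[BGR]{BGR}
W. Borho, P. Gabriel and R. Rentschler, \emph{Primideale in Einh\"ullenden
aufl\"osbarer Lie-Algebren}, Lecture Notes in Math. 357, Springer, 1973.

\bibitem[Br]{Br}
J.-L. Brylinski, \emph{A differential complex for Poisson manifolds},
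J. Differential Geom. \textbf{28} (1988), 93--114.

\bibitem[El]{El}
G. A. Elliott, \emph{On the $K$-theory of the $C^*$-algebra generated by a
projective representation of a torsion-free discrete abelian group}, in: Operator
Algebras and Group Representations I, Pitman, 1984, 157--184.

\bibitem[FFS]{FFS}
B. Feigin, G. Felder and B. Shoikhet, \emph{Hochschild cohomology of the Weyl
algebra and traces in deformation quantization}, Duke Math. J. \textbf{127}
(2005), 487--517.

\bibitem[GK]{GK}
I. M. Gelfand and A. A. Kirillov, \emph{Sur les corps li\'es aux alg\`ebres
enveloppantes des alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{31} (1966), 5--19.

\bibitem[GL]{GL}
K. R. Goodearl and S. Launois, \emph{The Dixmier--Moeglin equivalence and a
Gel'fand--Kirillov problem for Poisson polynomial algebras}, Bull. Soc. Math.
France \textbf{139} (2011), 1--39.

\bibitem[GZ]{GZ}
K. R. Goodearl and J. J. Zhang, \emph{Poisson fields of two variables},
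arXiv:2605.24835.

\bibitem[GLX]{GLX}
Z. Gui, S. Li and K. Xu, \emph{Geometry of localized effective theories, exact
semi-classical approximation and the algebraic index}, Comm. Math. Phys.
\textbf{382} (2021), 441--483.

\bibitem[HTWZ]{HTWZ}
H. Huang, X. Tang, X. Wang and J. J. Zhang, \emph{Poisson valuations},
arXiv:2309.05511.

\bibitem[Jo]{Jo}
A. Joseph, \emph{Proof of the Gelfand--Kirillov conjecture for solvable Lie
algebras}, Proc. Amer. Math. Soc. \textbf{45} (1974), 1--10.

\bibitem[Ka]{Ka}
C. Kassel, \emph{L'homologie cyclique des alg\`ebres enveloppantes}, Invent. Math.
\textbf{91} (1988), 221--251.

\bibitem[KK]{KK}
O. S. Kravchenko and B. A. Khesin, \emph{A central extension of the algebra of
pseudodifferential symbols}, Funct. Anal. Appl. \textbf{25} (1991), 152--154.

\bibitem[Lo]{Lo}
J.-L. Loday, \emph{Cyclic Homology}, 2nd ed., Springer, 1998.

\bibitem[Mc1]{Mc1}
J. C. McConnell, \emph{Representations of solvable Lie algebras and the
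Gelfand--Kirillov conjecture}, Proc. London Math. Soc. (3) \textbf{29} (1974),
453--484.

\bibitem[Mc2]{Mc2}
J. C. McConnell, \emph{Representations of solvable Lie algebras. II. Twisted group
rings}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{8} (1975), 157--178.

\bibitem[MR]{MR}
J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian Rings}, revised
ed., Amer. Math. Soc., 2001.

\bibitem[Pr]{Pr}
A. Premet, \emph{Modular Lie algebras and the Gelfand--Kirillov conjecture},
Invent. Math. \textbf{181} (2010), 395--420.

\bibitem[Ri]{Ri}
L. Richard, \emph{Sur les endomorphismes des tores quantiques}, Comm. Algebra
\textbf{30} (2002), 5283--5306.

\end{thebibliography}

\end{document}
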